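\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\hG}{\hat{G}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\Stab}{\mathrm{Stab}}

\begin{document}

\title{Amalgamation and Specialness:\\ A Combination Theorem without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a compact non-positively curved cube complex is virtually
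special if it splits acylindrically, along hyperplanes, into virtually
special pieces. The case of malnormal splittings removes the hyperbolicity
assumption from the combination theorem of Haglund and Wise. Specialness of
a piece is witnessed by a finite colouring of its hyperplanes. We show that
these colourings can be chosen to form an amalgamation pattern in the sense
of Otto, whose finite realisation then colours a finite cover of the whole
complex. The main tool is a form of coset acyclicity for finite quotients of
special groups. As applications we obtain a hierarchy theorem, which contains
the cubical case of Wise's theorem and needs no Dehn filling, and trivial
wall projections between distinct elevations of one malnormal subcomplex.
\end{abstract}

\noindent
mathematical subject classification: primary 20F65; secondary 20E06, 20E26,
20L05, 57M10

\tableofcontents

\section{Introduction}

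This paper concerns a local-to-global problem for finite covers of cube
complexes. A compact non-positively curved cube complex is \emph{virtually
special} if, in some finite cover, its hyperplanes avoid a short list of
pathologies. Its fundamental group is then linear over $\mathbb{Z}$ and has
many separable subgroups~\cite{HW08}. Suppose that a complex is cut along
disjoint hyperplanes and that every piece is virtually special. The
\emph{combination problem} asks when the good covers of the pieces can be
assembled into a good cover of the whole. Some hypothesis is needed, since
complexes glued from graphs can have infinite simple fundamental
groups~\cite{BM}. The combination theorem of Haglund and Wise~\cite{HW12}
gives a positive answer if the fundamental group is \emph{hyperbolic} and the
group of the cutting hyperplane is \emph{malnormal}. It is one of the
foundations of Wise's hierarchy theorem~\cite{Wise}, and hence of Agol's
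solution of the virtual Haken conjecture~\cite{Agol}. Shepherd~\cite{Shepherd}
extended several of its ingredients to non-hyperbolic groups. He left open a
non-hyperbolic combination theorem, and identified the main obstacle: control
of the wall projections between different elevations of one subcomplex.

Our main result, Theorem~\ref{main}, solves this problem. It shows that
\emph{every acylindrical splitting along hyperplanes with virtually special
pieces is virtually special}. Acylindricity means that all sufficiently long
paths in the Bass--Serre tree have finite stabilisers; malnormality is the
case of paths with two edges. No hyperbolicity is assumed of the whole group,
of the vertex groups or of the edge groups, and torsion is allowed.

The closest earlier results known to us all retain some hyperbolicity. Wise's
theorem dispenses with malnormality for hyperbolic groups, by means of the
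malnormal special quotient theorem~\cite{Wise,AGM}. Groves and
Manning~\cite{GM} and Oreg\'on-Reyes~\cite{Reyes} treat relatively hyperbolic
groups with virtually special peripheral subgroups. Huang and
Wise~\cite{HuangWise} admit splittings of finite stature, which need not be
acylindrical, but require hyperbolic vertex groups. None of these results
applies to an amalgam of two one-ended right-angled Artin groups over an
infinite subgroup, as in Example~\ref{raagex}.

\medskip
Our approach comes from Otto's work on \emph{amalgamation
patterns}~\cite{Otto}. Such a pattern is a finite family of finite structures
linked by partial isomorphisms. Otto makes it globally consistent by unfolding
it along a finite groupoid in which cosets intersect exactly as their
generator sets predict. We use this idea twice. First, specialness is
witnessed by a finite graph of colours for the hyperplanes. If the colourings
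of adjacent pieces match, their colour graphs form an amalgamation pattern,
and Otto's reduced product colours a finite cover of the whole complex.
Second, and this is the greater part of the work, we must make the colourings
match. We pass each of them on to the neighbouring pieces as a sparse partial
colouring, pass these on in turn, and so forth. Coset acyclicity ensures that
what has been passed across an edge does not come back across the same edge
(Proposition~\ref{transfer}). Acylindricity then lets the process stop after
boundedly many rounds.

\medskip
Several tools are taken from elsewhere. Our imitators are the canonical
completions of~\cite{HW08} in Shepherd's formulation. We rely on his theorem
that triple cosets are separable, and adapt his use of it and his hierarchies
of imitators~\cite{Shepherd}. That retractions force exact intersections of
cosets is a basic observation in~\cite{OttoAcyc,ABO}. The absorption of
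bounded contributions in a sufficiently deep cover, in Lemma~\ref{local},
follows the symmetric covering argument of~\cite{HW12}. A connection between
extension problems for partial isomorphisms and special cube complexes was
made in~\cite{AW}. The new steps are Proposition~\ref{transfer} and the
propagation argument of Section~\ref{propsec}.

\section{Splittings, colourings and amalgamation patterns}

\paragraph*{Basic conventions.}
A \emph{cubulated group} $G \acts X$ is a group with a proper and cocompact
action on a CAT(0) cube complex. Distances are measured in the $1$-skeleton,
and $X^0$ is the vertex set. For a convex subcomplex $Y$, we let $\cH(Y)$ be
the set of hyperplanes that cross $Y$ and identify it with the set of
hyperplanes of $Y$. Two of these cross in $Y$ if, and only if, they cross
in~$X$. An edge \emph{leaves} $Y$ if exactly one of its ends is in $Y$; its
hyperplane then does not cross $Y$. The carrier of a hyperplane $H$ is a
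product with $[0,1]$. Its two \emph{sides} are convex subcomplexes, crossed
by just the hyperplanes that cross~$H$.

Distinct hyperplanes are \emph{in contact} if they are dual to edges with a
common vertex. If they cross, any two such edges span a square; if not, they
\emph{osculate}. We write $d(H,H')$ for the distance between the carriers. It
can be computed in any convex subcomplex that both hyperplanes cross. Hence a
group acting cocompactly on $Y$ has finitely many orbits of pairs in $\cH(Y)$
at distance at most any given~$L$. We use the following standard facts
(see e.g.~\cite{BHS,HW12}).
\begin{itemize}
\item[(C1)]
For convex subcomplexes $A,B$, the gate projection $F \subseteq A$ of $B$ is
convex, its vertices have distance $d(A,B)$ from $B$, and
$\cH(F) = \cH(A) \cap \cH(B)$. There are pairwise disjoint shortest paths
$I_x$ from the vertices $x \in F^0$ to $B$ that all cross the same sequence
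of hyperplanes.
\item[(C2)]
The convex hull of a bounded neighbourhood of a convex subcomplex $Y$ lies in
a bounded neighbourhood of $Y$.
\item[(C3)]
The hyperplanes that cross both $H$ and $H'$ form finitely many orbits under
any finite-index subgroup of $\Stab(H) \cap \Stab(H')$.
\item[(C4)]
A geodesic of length $L = (D+2)\dim X$ crosses hyperplanes $H,H'$ with
$D \leq d(H,H') \leq L$.
\end{itemize}
Here (C3) follows from (C1): for a proper action, the intersection of two
cocompact sets is cocompact under the intersection of their groups. (C4) is
Dilworth's theorem.

A subgroup is \emph{convex} if it acts cocompactly on a convex subcomplex.
Hyperplane stabilisers and the trivial group are convex, and so are
conjugates and finite-index subgroups of convex subgroups. A claim holds for
all \emph{sufficiently deep} $N$ if it holds for all finite-index normal
subgroups $N$ inside some fixed subgroup of finite index.

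\subsection{Special subgroups}

\begin{defn}\label{specialdef}
A finite-index subgroup $N$ of $G \acts X$ is \emph{special} if it acts
freely and, for any hyperplanes $H \neq H'$ in contact,
\begin{itemize}
\item[(i)] $H' \notin NH$;
\item[(ii)] if $H$ and $H'$ osculate, then no $N$-translate of $H$ crosses $H'$.
\end{itemize}
$G \acts X$ is \emph{virtually special} if it has a special subgroup. The
\emph{colours} for $N$ are the $N$-orbits of hyperplanes. Two colours are
\emph{adjacent} if they have representatives that cross. An edge has the
colour of its hyperplane.
\end{defn}

Special subgroups are torsion-free, and their finite-index subgroups are
special. The edges at any one vertex have distinct colours.

This is the usual notion of virtual specialness. A compact special complex
has a finite cover without any self-osculation~\cite[Proposition~3.10]{HW08},
whose group is special in our sense. Conversely, for special $N$ only
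two-sidedness of hyperplanes can fail in $X/N$. Counting the edges of each
colour along a path from $x$ to $nx$ modulo~$2$ defines a homomorphism on $N$,
independent of $x$. By~(i) it is non-trivial on elements that swap the sides
of a hyperplane, so we may pass to its kernel.

\begin{fact}[Shepherd~\cite{Shepherd}]\label{triple}
In a virtually special cubulated group, any product of three convex subgroups
is closed in the profinite topology.
\end{fact}

The cases of one and two factors are from~\cite{HW08} and~\cite{Reyes}. It
follows that all sets $K_1aK_2bK_3$ with convex $K_i$ are closed. Recall that
a closed set not containing $1$ is disjoint from all sufficiently deep
subgroups.

\begin{lem}\label{deep}
Let $G \acts X$ be virtually special, and let $Q \leq G$ act cocompactly on
the convex subcomplex $Y$. For all sufficiently deep $N$:
\begin{itemize}
\item[(a)] if $n \in N$ and $nY \cap Y \neq \emptyset$, then $n \in Q$;
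\item[(b)] if $J$ is dual to an edge that leaves $Y$, then no $N$-translate
of $J$ crosses $Y$.
\end{itemize}
\end{lem}

\begin{proof}
The elements $g \notin Q$ with $gY \cap Y \neq \emptyset$ form finitely many
double cosets $QaQ$. In~(b), normality allows us to restrict $J$ to finitely
many representatives modulo $Q$. For each of them, the $g$ with
$gJ \in \cH(Y)$ form finitely many double cosets $Qa\Stab(J)$. All these sets
are closed and avoid $1$.
\end{proof}

\subsection{Acylindrical splittings}

\begin{defn}\label{splitdef}
A \emph{splitting} of $G \acts X$ is a non-empty $G$-invariant set of
pairwise non-crossing hyperplanes, called \emph{vertical}; all others are
\emph{horizontal}. Its dual tree $T$ has the vertical hyperplanes as edges.
The vertices $v$ of $T$ correspond to the components $X_v$ that remain when
the open carriers of the vertical hyperplanes are removed. The splitting is
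\emph{acylindrical} if, for some $k$, every non-backtracking path of $k$
edges in $T$ has finite pointwise stabiliser.
\end{defn}

Each $X_v$ is convex and its stabiliser $G_v$ acts cocompactly on it. We call
the $G_v \acts X_v$ the \emph{pieces}. After passing to a subgroup of index
at most $2$, which has the same pieces, we assume that $G$ preserves the
bipartition of $T$. The carrier of an edge $e = vw$ is $Y_e \times [0,1]$,
with cocompact stabiliser $G_e$. We identify $Y_e$ with its copy in $X_v$ and
with its copy in $X_w$, and put $\cH_v := \cH(X_v)$ and
$\cH_e := \cH(Y_e) = \cH_v \cap \cH_w$. For horizontal $H$, the vertices $v$
with $H \in \cH_v$ span a subtree of $T$.

\begin{lem}\label{overlap}
Let a splitting with virtually special pieces be acylindrical with
constant~$k$. There is $D$ such that, for every non-backtracking path
$e_1,\ldots,e_k$, any two hyperplanes in
$\cH_{e_1} \cap \cdots \cap \cH_{e_k}$ have distance less than $D$.
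\end{lem}

\begin{proof}
Choose special normal subgroups $S_v$ of the $G_v$, equivariantly in $v$. For
$e = vw$ put $S_e := S_v \cap S_w$. This group has at most $m$ orbits on the
edges of $X$ dual to $e$, for some $m$ independent of $e$.

Let the path have vertices $v_0,\ldots,v_k$, and apply (C1) to $X_{v_0}$ and
$X_{v_k}$. It suffices to show that $F$ has at most $D := m^k$ vertices. The
path $I_x$ crosses $e_i$ in an edge $\varepsilon_i(x)$, and it runs inside
$X_{v_i}$ from $\varepsilon_i(x)$ to $\varepsilon_{i+1}(x)$. If $F$ had more
vertices, there would be $x \neq y$ and $q_i \in S_{e_i}$ with
$\varepsilon_i(y) = q_i\varepsilon_i(x)$ for all $i$. For $1 \leq i < k$,
the parts of $I_y$ and $q_iI_x$ in $X_{v_i}$ start at the same vertex and
have the same colours for $S_{v_i}$, so they coincide. Thus $q_i$ and
$q_{i+1}$, which both lie in $S_{v_i}$, agree at a vertex and are equal.
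So $q_1$ fixes the path in $T$. It is non-trivial, hence of infinite order,
a contradiction.
\end{proof}

\subsection{Signals and imitators}

Let $N$ be special for $G \acts X$. For a vertex $x$ and a colour $a$, let
$x \cdot a$ be the other end of the edge of colour $a$ at $x$, and let
$x \cdot a := x$ if there is no such edge. This is an involution of $X^0$
that commutes with $N$.

\begin{defn}
A \emph{signal} on a CAT(0) cube complex $Z$, with \emph{target} $(X,N)$, is a
partial map $\mu$ from $\cH(Z)$ to the colours for $N$ that sends crossing
hyperplanes in its domain to adjacent colours. An \emph{imitator} of $\mu$ is
a map $\phi \colon Z^0 \rightarrow X^0$ such that, for every edge $zz'$ with
hyperplane $H$,
\[
\phi(z') = \begin{cases}
\phi(z) \cdot \mu(H) & \text{if } H \in \mathrm{dom}(\mu),\\
\phi(z) & \text{otherwise.}
\end{cases}
\]
The signal is \emph{bounded} if each of its imitators has finite image.
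\end{defn}

\begin{lem}\label{imit}
Let $\mu$ be a signal on $Z$ with target $(X,N)$.
\begin{itemize}
\item[(a)]
For $z \in Z^0$ and $x \in X^0$ there is a unique imitator with
$\phi(z) = x$. Hence every imitator of the restriction of $\mu$ to a convex
subcomplex extends uniquely to an imitator of $\mu$.
\item[(b)]
An imitator $\phi$ either \emph{collapses} a hyperplane $H$, i.e.\ maps each
of its dual edges to a vertex, or maps all of them to edges dual to one
hyperplane $\phi(H)$, of colour $\mu(H)$. If $H$ and $H'$ cross and are not
collapsed, then $\phi(H)$ and $\phi(H')$ cross.
\item[(c)]
$N$ acts on the imitators by $\phi \mapsto n \circ \phi$, freely and with
finitely many orbits. The automorphisms $g$ of $Z$ that preserve $\mu$ act by
$\phi \mapsto \phi \circ g$. If $\mu$ is bounded, the kernel of this second
action has finite index.
\end{itemize}
\end{lem}

\begin{proof}
Let $a,b$ be adjacent colours. If both occur at $x$, their edges span a
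square, by Definition~\ref{specialdef}(ii). It follows that $b$ occurs at
$x \cdot a$ if, and only if, it occurs at $x$, and then the two $b$-edges are
dual to the same hyperplane. In particular $a$ and $b$ commute on $X^0$.
Now (a) holds because $Z$ is simply connected, and (b) because the edges dual
to $H$ are connected through squares.

In~(c), the first claim follows from~(a). The imitator $\phi \circ g$ has the
same image as $\phi$ and is determined by one value. For bounded $\mu$ the
second action therefore has finite orbits. As it commutes with $N$, its
kernel is the intersection of finitely many stabilisers.
\end{proof}

\subsection{Amalgamation patterns}

An \emph{amalgamation pattern} over a finite multigraph $\I$ assigns a finite
relational structure, a \emph{site}, to each vertex. It assigns to each
directed edge a partial isomorphism between the sites at its ends, a
\emph{link}, such that reversed edges carry inverse links. A pattern lifts
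to any covering graph of $\I$. Consider the disjoint union of all sites and
identify elements along all links, with the images of the relations as
relations. The pattern is \emph{globally consistent} if every site embeds
into this quotient as an induced substructure. We need the following part
of~\cite[Theorem~4.2]{Otto}.

\begin{fact}[Otto]\label{otto}
Every amalgamation pattern over a finite connected multigraph $\I$ lifts to a
globally consistent pattern over some finite connected covering graph
of~$\I$.
\end{fact}

The covering is a component of the Cayley graph of a suitable finite
groupoid, and the quotient structure is the \emph{reduced product}. Empty
sites, which are excluded in~\cite{Otto}, can be padded with an isolated
element.

\begin{rem}
We only use binary relations, for which there is also a short direct proof.
Pad the sites to a common size, extend the links to bijections, and pass to a
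finite cover in which closed walks induce the identity. Now forget the
padding. Each site injects into the quotient, and the sites and links that
contain a given element $a$ of the quotient form a connected subgraph $\I_a$.
Pass further to the mod~$2$ homology cover. Suppose that two elements, over
$a$ and $b$, both occur at two sites, over $s$ and $t$. This gives walks from
$s$ to $t$ in $\I_a$ and in $\I_b$ with the same edge chain modulo~$2$. That
chain contains a path from $s$ to $t$ in $\I_a \cap \I_b$, whose links
preserve the relations between $a$ and $b$.
\end{rem}

\section{Coset acyclicity in special groups}

In this section $G \acts X$ is virtually special. A \emph{convex family} is a
$G$-set $\cE$ with finitely many orbits, with an equivariant assignment of
convex subcomplexes $Y_e$ on which the stabilisers $G_e$ act cocompactly. We
write $\cH_e$ for $\cH(Y_e)$. Examples are the sides of hyperplanes and, in a
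piece $X_v$ of a splitting, the $Y_e$ for the edges $e$ at $v$.

\subsection{Lifting cycles}

In a finite quotient of $X$, a member of a convex family may meet two nearby
hyperplanes at unrelated places. The first lemma traces such a cycle back to
a configuration in $X$, at the price of passing to a larger subgroup.

\begin{lem}\label{lift}
Let $\cE$ be a convex family, $N \lhd G$ of finite index, and
$L \in \mathbb{N}$. All sufficiently deep $N' \leq N$ have the following
property. If $d(H,H') \leq L$, $f \in \cE$, $g,g' \in N'$ and
$gH, g'H' \in \cH_f$, then there is $n \in N$ with
\begin{equation}\label{pos}
n^{-1}H \in (N \cap G_f)\,gH
\quad\text{and}\quad
n^{-1}H' \in (N \cap G_f)\,g'H'.
\end{equation}
\end{lem}

\begin{proof}
The claim is $G$-invariant, so we may fix $(H,H')$ among finitely many pairs.
Let $K,K'$ be the stabilisers of $H,H'$ in $N$, and let
$N_f := N \cap G_f$. For $f \in \cE$ and $J,J' \in \cH_f$ put
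\[
R := \{ n \in N \colon n^{-1}H \in N_fJ \}, \qquad
R' := \{ n \in N \colon n^{-1}H' \in N_fJ' \}.
\]
If non-empty, these are double cosets $KaN_f$ and $K'a'N_f$. So $RR'^{-1}$ is
closed by Fact~\ref{triple}. This set only depends on $(f,N_fJ,N_fJ')$, and
it does not change when that triple is translated by an element of $N$. Hence
only finitely many such sets arise. Let $N'$ avoid those that do not
contain~$1$. For $J = gH$ and $J' = g'H'$ we have
$g^{-1}g' \in RR'^{-1} \cap N'$. So $1 \in RR'^{-1}$, and any
$n \in R \cap R'$ is as required.
\end{proof}

\subsection{Exact intersections of cosets}

Let $N$ be special and fix a vertex $o$. For a set $\alpha$ of colours, let
$X[\alpha]$ be the set of vertices reachable from $o$ along edges with colours
in $\alpha$. Let $N[\alpha]$ be its stabiliser in $N$. An element of $N$ lies
in $N[\alpha]$ as soon as it maps one vertex of $X[\alpha]$ into $X[\alpha]$.

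Restrict the colouring to the hyperplanes with colours in $\alpha$. This is a
signal on $X$ with target $(X,N)$; let $\rho_\alpha$ be its imitator with
$\rho_\alpha(o) = o$. Following paths from $o$, we see that $\rho_\alpha$
retracts $X^0$ onto $X[\alpha]$ and maps $X[\alpha']$ into
$X[\alpha \cap \alpha']$. By Lemma~\ref{imit}(c), the equation
\[
\rho_\alpha \circ g = \theta_\alpha(g) \circ \rho_\alpha
\]
defines a homomorphism $\theta_\alpha$ into $N$ on a finite-index subgroup of
$N$, namely the stabiliser of the orbit $N\rho_\alpha$. Evaluation at $o$
shows that $\theta_\alpha$ has values in $N[\alpha]$, that it is defined and
the identity on $N[\alpha]$, and that it maps $N[\alpha']$ into
$N[\alpha \cap \alpha']$ where defined.

\begin{lem}\label{acyc}
Fix a set $\beta$ of colours. Let $B$ consist of the elements of $N$ on which
every composition of maps $\theta_\alpha$ with $\alpha \supseteq \beta$ is
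defined. Then $B$ is a finite-index subgroup, and these $\theta_\alpha$
restrict to endomorphisms of $B$. Every finite-index subgroup of $B$ contains
a finite-index subgroup $\hG$ that is invariant under all endomorphisms
of~$B$. For such $\hG$ and $\alpha,\alpha' \supseteq \beta$,
\begin{equation}\label{two}
B \cap \hG N[\alpha] \cap \hG N[\alpha'] \;\subseteq\; \hG N[\alpha \cap \alpha'].
\end{equation}
\end{lem}

In the terminology of~\cite{Otto}, (\ref{two}) says that the subgroups indexed
by the colour sets admit no coset cycles of length~$2$ in the finite group
$B/\hG$.

\begin{proof}
The composition $\theta_{\alpha_j} \circ \cdots \circ \theta_{\alpha_1}$ has
values in $N[\alpha_1 \cap \cdots \cap \alpha_j]$. A further factor
$\theta_\alpha$ changes nothing if $\alpha$ contains this intersection. So
there are only finitely many compositions, each defined on a finite-index
subgroup. This proves the claims about $B$. Since $B$ is finitely generated,
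we can take for $\hG$ the intersection of the kernels of all homomorphisms
from $B$ to a suitable finite group.

Let $b = gh = g'h' \in B$ with $g,g' \in \hG$, $h \in N[\alpha]$ and
$h' \in N[\alpha']$. Then $h,h' \in B$, and
$\theta_\alpha(g)\,h = \theta_\alpha(g')\,\theta_\alpha(h')$. So $h$, and
with it $b$, lies in $\hG N[\alpha \cap \alpha']$.
\end{proof}

\subsection{Transfers}

We now combine the two lemmas. The map $\pi$ below will serve to extend
signals from $Y_e$ to $X$. What matters in~(c) is the inequality $nf \neq e$,
which Lemma~\ref{lift} alone does not provide.

\begin{prop}\label{transfer}
Let $\cE$ be a convex family, $e \in \cE$, $N \lhd G$ of finite index, and
$L \in \mathbb{N}$. There are a finite-index subgroup $\hG \leq N$ and a
retraction homomorphism $\theta \colon \hG \rightarrow \hG \cap G_e$ such
that:
\begin{itemize}
\item[(a)]
$\pi(gH) := \theta(g)H$, for $g \in \hG$ and $H \in \cH_e$, is a well-defined
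map $\pi \colon \hG\cH_e \rightarrow \cH_e$ that sends crossing pairs to
crossing pairs;
\item[(b)]
$G_e$ normalises $\hG$, and $\theta$ and $\pi$ are $G_e$-equivariant;
\item[(c)]
if $H,H' \in \cH_e$, $d(H,H') \leq L$, $f \in \cE \setminus \hG e$,
$g,g' \in \hG$ and $gH,g'H' \in \cH_f$, then some $n \in N$ satisfies
both~(\ref{pos}) and $nf \neq e$.
\end{itemize}
\end{prop}

We call $(\hG,\theta,\pi)$ a \emph{transfer} for $e$, $N$ and $L$.

\begin{proof}
Put $P := G_e$. Call a pair $H,H' \in \cH_e$ at distance at most $L$
\emph{rigid} if
\[
N \cap \Stab(H) \cap \Stab(H') \subseteq P.
\]
There are finitely many $P$-orbits of rigid pairs. By (C3), the hyperplanes
that cross both members of some rigid pair also form finitely many
$P$-orbits. By (C2), they all cross one convex subcomplex
$Y^+ \supseteq Y_e$ on which $P$ acts cocompactly.

\medskip\noindent\emph{The colouring.}
Let $N_0 \leq N$ be special, normal in $G$, and as in Lemma~\ref{deep} for
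$Y^+$ and $P$. Let $N_1 \leq N_0$ be as in Lemma~\ref{lift} for $N_0$, $L$
and the family of sides of hyperplanes. We use the colours for $N_1$ and a
base vertex $o \in Y_e$. Let $\beta$ be the set of colours of $\cH(Y^+)$. No
edge that leaves $Y^+$ has its colour in $\beta$. So $X[\beta]$ is the vertex
set of $Y^+$, and $N_1[\beta] = N_1 \cap P$.

For $H \in \cH_e$ let $\alpha(H)$ consist of $\beta$ and all colours adjacent
to the colour of $H$. The carrier of $H$ is connected, meets $Y^+$ and has
its colours in $\alpha(H)$. So its vertices lie in $X[\alpha(H)]$. We claim
that for rigid pairs
\begin{equation}\label{rigid}
X[\alpha(H) \cap \alpha(H')] = X[\beta].
\end{equation}
Otherwise some edge that leaves $Y^+$ has a hyperplane $J$ that is crossed by
$N_1$-translates of both $H$ and $H'$. By the choice of $N_1$, some
$N_0$-translate of $J$ then crosses both $H$ and $H'$, and hence crosses
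$Y^+$. This contradicts the choice of $N_0$.

\medskip\noindent\emph{The subgroup.}
Let $B \leq N_1$ be as in Lemma~\ref{acyc}, and let $N_2 \leq B$ be normal of
finite index in $G$. Let $N_3 \leq N_2$ be as in Lemma~\ref{lift} for $N_2$,
$L$ and $\cE$. Choose $\hG \leq N_3$ as in Lemma~\ref{acyc}, and let $\theta$
be the restriction of $\theta_\beta$. It retracts $\hG$ onto
$\hG \cap N_1[\beta] = \hG \cap P$.

Since $\rho_\beta$ is the identity on $Y^+$, we have
$\rho_\beta(gH) = \theta(g)H$ for $g \in \hG$ and $H \in \cH_e$. So (a)
follows from Lemma~\ref{imit}(b). For~(b), any $p \in P$ permutes the colours
and preserves $\beta$. For $\alpha \supseteq \beta$, the imitator
$\rho_\alpha$ is characterised by being the identity on $Y^+$, whence
$p \circ \rho_\alpha \circ p^{-1} = \rho_{p\alpha}$. So $p$ commutes with
$\rho_\beta$, normalises $B$, and normalises its characteristic
subgroup~$\hG$.

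\medskip\noindent\emph{Proof of (c).}
By the choice of $N_3$, some $n \in N_2$ satisfies~(\ref{pos}). We are done
unless $nf = e$. In that case, if $(H,H')$ is not rigid, replace $n$ by $hn$,
where $h \in N \setminus P$ stabilises $H$ and $H'$.

It remains to exclude that $nf = e$ for a rigid pair. Put
$b := n^{-1} \in B$, so that $f = be$. The hyperplanes $H$ and $b^{-1}gH$
both lie in $\cH_e$ and have the same colour. So the vertices of both
carriers lie in $X[\alpha(H)]$, and $b^{-1}g \in N_1[\alpha(H)]$. Thus
$b \in \hG N_1[\alpha(H)]$, and likewise $b \in \hG N_1[\alpha(H')]$. By
(\ref{two}) and~(\ref{rigid}), $b \in \hG N_1[\beta] \subseteq \hG P$. This
gives $f \in \hG e$, contrary to assumption.
\end{proof}

\section{From local to global colourings}

We now fix a splitting of a cubulated group $G \acts X$ that has virtually
special pieces and is acylindrical with constant $k \geq 2$. Let $D$ be as in
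Lemma~\ref{overlap} and $L := (D+2)\dim X$. A pair of hyperplanes is
\emph{critical} if $D \leq d(H,H') \leq L$. Let $U$ be a set of
representatives for the finitely many orbits of vertices of $T$.

\subsection{Propagating signals}\label{propsec}

We choose one system of transfers for each of $k-1$ rounds, beginning with
the last round. Put $N_v^{k-1} := G_v$. For $i = k-1,\ldots,1$:
\begin{itemize}
\item[--]
for each directed edge $e$ of $T$, with head $v$, let
$(\hG^i_e,\theta^i_e,\pi^i_e)$ be a transfer for $e$, $N^i_v$ and $L$ in
$G_v \acts X_v$, with respect to the family of edges at $v$;
\item[--]
by Lemma~\ref{deep}(a), let $N^{i-1}_w \lhd G_w$ be of finite index and such
that
\begin{equation}\label{levels}
N^{i-1}_w \cap G_e \subseteq \hG^i_e \quad\text{for all $e$ with tail $w$.}
\end{equation}
\end{itemize}
Finally let $C_v \lhd G_v$ be special and as in Lemma~\ref{lift} for $N^0_v$,
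$L$ and the edges at $v$. We write $c_v$ for the associated colouring of
$\cH_v$. All choices are made for finitely many orbit representatives and
extended $G$-equivariantly, which Proposition~\ref{transfer}(b) permits. In
expressions like $\hG^i_e e$ the direction of $e$ only serves to select the
transfer; the orbit is a set of undirected edges.

\begin{defn}
A path $v_0,e_1,v_1,\ldots,e_j,v_j$ in $T$, with $j \leq k$ and $e_i$ directed
towards $v_i$, is \emph{admissible} if $e_{i+1} \notin \hG^i_{e_i}e_i$ for
$1 \leq i < j$. We let $\Lambda_v$ be the set of all partial maps
\begin{equation}\label{signal}
\mu = c_u \circ g \circ \pi^1_{e_1} \circ \cdots \circ \pi^j_{e_j}
\end{equation}
on $\cH_v$, for admissible paths of length $0 \leq j \leq k-1$ with
$v_j = v$, and for $g \in G$ with $u := gv_0 \in U$.
\end{defn}

By Proposition~\ref{transfer}(a), such a $\mu$ is a signal on $X_v$ with
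target $(X_u,C_u)$. We regard the target as part of the signal. The system of
the $\Lambda_v$ is invariant under $h \colon \mu \mapsto \mu \circ h^{-1}$ for
$h \in G$.

\begin{lem}\label{finite}
Each $\Lambda_v$ is finite.
\end{lem}

\begin{proof}
We use induction on $j$ in~(\ref{signal}). The case $j = 0$ holds as $C_u$
has finite index in $G_u$. For $j \geq 1$ the signal has the form
$\nu \circ \pi^j_e$, where $e$ is directed from some $w$ to $v$. There are
finitely many $G_v$-orbits of such $e$ and, for each $e$, finitely many
$\nu$. The latter are permuted by $G_w$, so the stabiliser $S$ of $\nu$ in
$G_e$ has finite index. Since $\pi^j_e(gH) = \theta^j_e(g)\pi^j_e(H)$, the
signal $\nu \circ \pi^j_e$ is invariant under $(\theta^j_e)^{-1}(S)$. Its
$G_v$-orbit is therefore finite.
\end{proof}

\begin{lem}\label{dies}
Let $v_0,e_1,\ldots,e_k,v_k$ be admissible, and let $\mu$ be a
signal~(\ref{signal}) for its initial part of length $k-1$. Then the
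restriction of $\mu$ to $Y_{e_k}$ is bounded.
\end{lem}

\begin{proof}
After translation, $v_0 = u$ and $g = 1$. Put
\[
\cJ_k := \cH_{e_k}, \qquad
\cJ_i := \cH_{e_i} \cap \hG^i_{e_i}\cJ_{i+1} \quad (1 \leq i < k).
\]
The map $\pi^i_{e_i}$ moves hyperplanes within their $\hG^i_{e_i}$-orbits, so
it maps $\cJ_{i+1}$ into $\cJ_i$ where defined. Hence $\mu$ maps $\cH_{e_k}$
into $c_u(\cJ_1)$. By~(\ref{levels}), the set $\cJ_{i+1}$ is invariant under
$N^i_{v_i} \cap G_{e_{i+1}}$ for $0 \leq i < k$.

We show by downward induction on $i$:
\begin{quote}
for every critical pair in $\cJ_i$ there is a non-backtracking path of
$k-i+1$ edges, beginning with $v_{i-1},e_i$, such that both hyperplanes lie
in $\cH_e$ for all its edges $e$.
\end{quote}
This is clear for $i = k$. Let $i < k$ and let $H,H' \in \cJ_i$ be critical.
Choose $g,g' \in \hG^i_{e_i}$ with $gH,g'H' \in \cJ_{i+1}$. By admissibility,
Proposition~\ref{transfer}(c) applies with $f = e_{i+1}$. With the invariance
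of $\cJ_{i+1}$, it yields $n \in G_{v_i}$ such that $ne_{i+1} \neq e_i$ and
$n^{-1}H, n^{-1}H' \in \cJ_{i+1}$. Take the path for this critical pair,
translate it by $n$, and put $e_i$ in front. This is the required path.

By the case $i = 1$ and Lemma~\ref{overlap}, $\cJ_1$ contains no critical
pair. Now suppose that a critical pair $J,J' \in \cH_u$ had both its colours
in $c_u(\cJ_1)$. Then $gJ,g'J' \in \cJ_1$ for some $g,g' \in C_u$. By the
choice of $C_u$ and the invariance of $\cJ_1$, we would get
$n^{-1}J,n^{-1}J' \in \cJ_1$ for a single $n$, which is impossible.

Any two vertices in the image of an imitator of the restricted signal are
joined by a path with colours in $c_u(\cJ_1)$. So all hyperplanes that
separate them have such colours. By (C4) their distance is less than $L$.
\end{proof}

\begin{prop}\label{match}
Let $f = vw$ be an edge of $T$ and $\mu \in \Lambda_v$. Then the restriction
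of $\mu$ to $Y_f$ is bounded, or it is also the restriction of a signal in
$\Lambda_w$.
\end{prop}

\begin{proof}
Write $\mu$ as in~(\ref{signal}). Suppose first that the path remains
admissible when extended by $f$. If $j = k-1$, Lemma~\ref{dies} applies. If
$j < k-1$, direct $f$ towards $w$. Then $\mu \circ \pi^{j+1}_f \in \Lambda_w$
agrees with $\mu$ on $\cH_f$, where $\pi^{j+1}_f$ is the identity.

Otherwise $j \geq 1$ and $f = ge$ for $e := e_j$ and some $g \in \hG^j_e$.
Write $\mu = \nu \circ \pi^j_e$ with $\nu \in \Lambda_{v_{j-1}}$, and put
$h := g\,\theta^j_e(g)^{-1}$. Then $he = f$ and $\theta^j_e(h) = 1$. So
$\mu(hH) = \nu(H)$ for $H \in \cH_e$, with both sides defined in the same
cases. Thus $\mu$ agrees on $\cH_f$ with $\nu \circ h^{-1} \in \Lambda_w$.
\end{proof}

\subsection{Local consistency}

The signals are now fixed. It remains to decide how finely to record the
positions of their imitators. For an edge $e = vw$ let $Q_e$ consist of those
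$q \in C_v \cap C_w \leq G_e$ that
\begin{itemize}
\item[--] preserve every signal in $\Lambda_v \cup \Lambda_w$, and
\item[--] satisfy $\phi \circ q = \phi$ for every imitator $\phi$ of every
bounded restriction of one of these signals to $Y_e$.
\end{itemize}
By Lemmas~\ref{finite} and~\ref{imit}(c), $Q_e$ has finite index in $G_e$.
Choose finite-index normal subgroups $M_v \leq C_v$ of $G_v$, equivariantly,
so deep that for every edge $e$ directed towards $v$
\begin{equation}\label{depth}
M_v \subseteq (\theta^1_e)^{-1}(Q_e),
\end{equation}
and such that Lemma~\ref{deep} holds for $M_v$, $Y_e$ and $G_e$.

Let $\Phi_v$ be the set of all imitators of signals in $\Lambda_v$. For
$\phi \in \Phi_v$ with values in $X_u$ write $M_\phi := M_u$.

\begin{defn}
Let $A_v$ consist of those $h \in M_v$ that preserve all signals in
$\Lambda_v$ and satisfy $\phi \circ h \in M_\phi\phi$ for all
$\phi \in \Phi_v$. For $H,H' \in \cH_v$ put
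\begin{itemize}
\item[--] $H \equiv_v H'$ if every $\phi \in \Phi_v$ either collapses both,
or collapses neither and satisfies $\phi(H') \in M_\phi\phi(H)$;
\item[--] $H \bowtie_v H'$ if, for every $\phi \in \Phi_v$ that collapses
neither, some $M_\phi$-translate of $\phi(H)$ crosses $\phi(H')$.
\end{itemize}
\end{defn}

These data are $G$-equivariant. By Lemmas~\ref{finite} and~\ref{imit}, $A_v$
is a finite-index normal subgroup of $G_v$, and it preserves each class of
the equivalence relation $\equiv_v$. The relation $\bowtie_v$ only depends on
$\equiv_v$-classes, and it holds for all crossing pairs. So
\[
\cA_v := (\cH_v/{\equiv_v},\, \bowtie_v)
\]
is a finite structure on which $A_v$ acts trivially.

If $gv = u \in U$, then $g \colon X_v^0 \rightarrow X_u^0$ is itself an
imitator of $c_u \circ g$, and it collapses nothing. Therefore
\begin{equation}\label{fine}
\begin{array}{lcl}
H \equiv_v H' &\Rightarrow& mH = H' \text{ for some } m \in M_v,\\
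H \bowtie_v H' &\Rightarrow& mH \text{ crosses } H' \text{ for some } m \in M_v.
\end{array}
\end{equation}

\begin{lem}\label{local}
For every edge $e = vw$, the relations $\equiv_v$ and $\equiv_w$ agree on
$\cH_e$, the relations $\bowtie_v$ and $\bowtie_w$ agree on $\cH_e$, and
$A_v \cap G_e = A_w \cap G_e$.
\end{lem}

\begin{proof}
By symmetry it suffices to pass from $v$ to $w$. Direct $e$ towards $v$ and
write $\theta,\pi$ for $\theta^1_e,\pi^1_e$. By Proposition~\ref{match} and
Lemma~\ref{imit}(a), each $\phi \in \Phi_w$ is of at least one of two kinds:
\begin{itemize}
\item[(i)] on $Y_e$ it agrees with a member of $\Phi_v$;
\item[(ii)] on $Y_e$ it satisfies $\phi \circ q = \phi$ for all $q \in Q_e$.
\end{itemize}

Let $H,H' \in \cH_e$ with $H \bowtie_v H'$. Imitators of kind~(i) inherit the
defining condition of $\bowtie_w$. By~(\ref{fine}), $mH$ crosses $H'$ for some
$m \in M_v$. Applying $\pi$, we find that $qH$ crosses $H'$ for
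$q := \theta(m)$, and $q \in Q_e$ by~(\ref{depth}). An imitator of kind~(ii)
treats $H$ and $qH$ alike, so it satisfies the condition by
Lemma~\ref{imit}(b). Hence $H \bowtie_w H'$. The argument for $\equiv$ is the
same, with equality in place of crossing.

Let $h \in A_v \cap G_e$. Then $h = \theta(h) \in Q_e$, so $h$ lies in $C_w$
and preserves the signals in $\Lambda_w$. For $\phi$ of either kind,
$\phi \circ h$ agrees on $Y_e$ with $m \circ \phi$ for some $m \in M_\phi$.
By Lemma~\ref{imit}(a) they agree on $X_w$. Apply this to $\phi = g$, where
$gw = u \in U$. As $C_u$ acts freely, $ghg^{-1} = m \in M_u$. So $h \in M_w$,
and $h \in A_w$.
\end{proof}

\subsection{Global consistency in the reduced product}

\begin{theo}\label{main}
If a cubulated group $G \acts X$ has an acylindrical splitting with virtually
special pieces, then $G \acts X$ is virtually special.
\end{theo}

\begin{proof}
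By Lemma~\ref{local}, $G$ maps onto the fundamental group of a finite graph
of finite groups, with vertex groups $G_v/A_v$ and edge groups
$G_e/(A_v \cap G_e)$. That group is virtually free~\cite{Serre}. The preimage
$G'$ of a free normal subgroup of finite index satisfies $G' \cap G_v = A_v$
for all $v$. It is torsion-free, since its finite subgroups fix vertices of
$T$. So it acts freely on $X$.

\medskip\noindent\emph{The pattern.}
Let $\I := T/G'$. As $A_v$ acts trivially on $\cA_v$, the structures $\cA_v$
along one $G'$-orbit of vertices are canonically identified. We take them as
the sites over $\I$. For $e = vw$, the link sends the $\equiv_v$-class of
$H \in \cH_e$ to its $\equiv_w$-class. It is a partial isomorphism by
Lemma~\ref{local}.

By Fact~\ref{otto}, this pattern becomes globally consistent over a finite
connected cover $\hat{\I}$, with reduced product $\cA$. We have
$\hat{\I} = T/G''$, where $G''$ is the preimage of $\pi_1\hat{\I}$ under
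$G' \rightarrow \pi_1\I$. For a horizontal hyperplane $H$, the links identify
the classes of $H$ in all $\cA_v$ with $H \in \cH_v$. This gives a
$G''$-invariant map $\kappa$ from the horizontal hyperplanes to $\cA$. Global
consistency means that for $H,H' \in \cH_v$
\begin{equation}\label{global}
\kappa(H) = \kappa(H') \Leftrightarrow H \equiv_v H',
\qquad
\kappa(H) \bowtie \kappa(H') \Leftrightarrow H \bowtie_v H'.
\end{equation}
We show that $G''$ is special. Let $H \neq H'$ be in contact at a vertex of
$X_v$, and let $g \in G''$.

\medskip\noindent\emph{Two horizontal hyperplanes.}
These are in contact within $X_v$, where $M_v$ is special. If $gH = H'$, then
$H' \in M_vH$ by~(\ref{global}) and~(\ref{fine}), which is impossible. If
$gH$ crosses $H'$, they cross within some $X_w$, so
$\kappa(H) \bowtie \kappa(H')$. By~(\ref{global}) and~(\ref{fine}), an
$M_v$-translate of $H$ crosses $H'$. Hence $H$ and $H'$ do not osculate.

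\medskip\noindent\emph{Two vertical hyperplanes.}
These are distinct edges $e,e'$ at $v$ such that $Y_e$ meets $Y_{e'}$. Their
translates never cross. If $ge = e'$, then $g$ fixes $v$, as it preserves the
bipartition of $T$. So $g \in A_v \subseteq M_v$, and Lemma~\ref{deep}(a)
gives $g \in G_e$, a contradiction.

\medskip\noindent\emph{One of each.}
Let $H$ be horizontal and $H' = e$ vertical; they lie in different orbits. If
they osculate, then $H$ is dual to an edge of $X_v$ that leaves $Y_e$.
Suppose that $gH$ crosses $e$. Then $gH \in \cH_e \subseteq \cH_v$ and
$\kappa(gH) = \kappa(H)$. So $gH \in M_vH$ by~(\ref{global})
and~(\ref{fine}), which contradicts Lemma~\ref{deep}(b).
\end{proof}

\section{Two applications}

\subsection{Malnormal splittings and hierarchies}

A subgroup $P \leq G$ has \emph{finite height} if, for some $k$, the
intersection of the conjugates $g_iPg_i^{-1}$ is finite for any $k$ distinct
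cosets $g_iP$. Malnormal subgroups have finite height.

\begin{cor}\label{malnormal}
Let $\bar{X}$ be a compact connected non-positively curved cube complex with
an embedded two-sided hyperplane $\bar{H}$. Suppose that each component of
the complement of the open carrier of $\bar{H}$ is virtually special. Then
$\bar{X}$ is virtually special in each of these cases:
\begin{itemize}
\item[(a)] $\pi_1\bar{H}$ is malnormal, or just of finite height, in
$\pi_1\bar{X}$;
\item[(b)] $\bar{H}$ separates, and $\pi_1\bar{H}$ is malnormal in the
fundamental group of one of the two components.
\end{itemize}
\end{cor}

\begin{proof}
The lifts of $\bar{H}$ form a splitting of the universal cover. In~(a) it is
acylindrical by the definition of height. In~(b), every non-backtracking path
of three edges has an interior vertex of the malnormal type, so its
stabiliser is trivial.
\end{proof}

The malnormal case of~(a) is the theorem of~\cite{HW12} without its
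hyperbolicity assumption.

\begin{exam}\label{raagex}
Let $R$ be the right-angled Artin group on the path $a - b - c - d$. Let
$P \neq 1$ be a finitely generated malnormal subgroup of the free group
$\langle a,d \rangle$ that contains no conjugate of a non-trivial power of $a$
or $d$. No generator commutes with both $a$ and $d$, so $P$ is malnormal in
$R$. The core graph of $P$ maps by a local isometry to the Salvetti complex
of $R$, and also to a product of two roses. By
Corollary~\ref{malnormal}(b), the double mapping cylinder is virtually
special. Neither vertex group is hyperbolic, and $P$ has infinite height in
the second one. Both are thick in the sense of~\cite{BDM} and $P$ is
infinite, so the amalgam is not hyperbolic relative to proper subgroups.
\end{exam}

Call a cubulated group \emph{acylindrically decomposable} if it is virtually
special or, inductively in finitely many steps, has an acylindrical splitting
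with acylindrically decomposable pieces.

\begin{cor}\label{hierarchy}
Acylindrically decomposable cubulated groups are virtually special. This
includes every hyperbolic cubulated group in which no hyperplane crosses one
of its own translates.
\end{cor}

\begin{proof}
The first claim follows from Theorem~\ref{main} by induction. For the second,
split along one orbit of hyperplanes. Their stabilisers are quasiconvex and
so have finite height~\cite{GMRS}; hence the splitting is acylindrical. The
pieces satisfy the same hypotheses and have fewer orbits of edges. The
induction ends with finite groups acting on a point.
\end{proof}

The second claim is known: it is the cubical case of Wise's hierarchy
theorem~\cite{Wise}. The present proof uses neither small cancellation nor
the malnormal special quotient theorem.

\subsection{Trivial wall projections}

Let $\bar{Y}$ be a subcomplex of a cube complex, and let $\bar{Z}$ map to that
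complex. The \emph{wall projection} of $\bar{Z}$ onto $\bar{Y}$ consists of
the vertices of $\bar{Y}$ and of those cubes of $\bar{Y}$ whose hyperplanes
all meet the image of $\bar{Z}$. It is \emph{trivial} if all its loops are
null-homotopic. The following was shown for hyperbolic groups in~\cite{HW12}.
Without hyperbolicity, \cite[Theorem~1.7]{Shepherd} treats elevations of two
different complexes and leaves open the case $i = 1$.

\begin{cor}\label{wall}
Let $\bar{Y}_1,\ldots,\bar{Y}_m \rightarrow \bar{X}$ be local isometries of
compact connected virtually special cube complexes, such that the
$\pi_1\bar{Y}_i$ form a malnormal family in $\pi_1\bar{X}$. Then some finite
cover of $\bar{X}$ contains an embedded elevation of $\bar{Y}_1$ onto which
every other elevation of every $\bar{Y}_i$, including $i = 1$, has trivial
wall projection.
\end{cor}

\begin{proof}
The elevations to the universal cover $X$ form a convex family $\cE$.
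Attaching the mapping cylinders of the $\bar{Y}_i$ to $\bar{X}$ gives a
splitting whose tree is a star with edge set $\cE$. By malnormality,
Lemma~\ref{overlap} applies with $k = 2$. With $L$ and critical pairs defined
as before, no critical pair crosses two members of $\cE$.

Let $e \in \cE$ lie over $\bar{Y}_1$. Let $N$ be special, normal and as in
Lemma~\ref{deep} for $Y_e$ and $G_e$, and take a transfer for $e$, $N$
and~$L$. Then $Y_e/(\hG \cap G_e)$ embeds in $X/\hG$. Any other elevation
comes from some $f \notin \hG e$. By Proposition~\ref{transfer}(c), a critical
pair in $\cH_e \cap \hG\cH_f$ would cross both $Y_e$ and some $Y_{nf}$ with
$nf \neq e$, so there is none. By (C4), the preimage of the wall projection
in $Y_e$ has finite components. As $\hG$ is torsion-free, these have trivial
stabilisers, so all loops in the wall projection lift to loops in~$X$.
\end{proof}

\begin{rem}
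Two related questions are not settled here. One is Shepherd's conjecture that
virtually special groups command their almost malnormal families of convex
subgroups~\cite[Conjecture~1.5]{Shepherd}. Lemma~\ref{local} makes the groups
$A_v \cap G_e$ agree, but does not prescribe them. The other is whether
acylindricity in Theorem~\ref{main} can be weakened to finite stature, as it
can for hyperbolic pieces~\cite{HuangWise}. In that setting the propagation
of signals need not terminate.
\end{rem}

\end{document}
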